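\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\calE}{\mathcal E}
\newcommand{\calW}{\mathcal W}
\newcommand{\calR}{\mathcal R}
\newcommand{\calN}{\mathcal N}
\newcommand{\dd}{\mathrm d}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\weakto}{\rightharpoonup}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vir}{Vir}

\begin{document}

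\title{Mean-field limits of Coulomb systems with one uncontrolled leader}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the mean-field limits of the repulsive Coulomb system on the three-dimensional torus, with no cutoff, noise or control, when the particles may carry unequal small weights and the initial data converge weakly and in energy. Every limit satisfies the continuity equation, the momentum balance with a positive semidefinite defect stress, and the energy inequality. Conversely, every solution of these three constraints with density in $L^\infty_tL^q_x$, $q>3$, is a limit. For the converse it is enough to add one very light particle, the leader, to a crowd of identical followers. For regular solutions the followers can be sampled independently, the initial energy of the leader can be arbitrarily small, and the direction of its initial velocity selects the limit. Exact Coulomb trajectories of this kind converge to classical solutions of the Vlasov--Poisson system on any bounded time interval, and also to solutions of collisional kinetic equations and of the compressible Euler--Poisson system.
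\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Models of collective motion are usually studied through continuum equations, which are meant to describe the agents when their number is large. In leader-follower models, one also asks how far a few distinguished agents can influence the rest \cite{FPR}. Albi, Choi, Piu and Song \cite{ACPS} justified a hierarchy of such continuum descriptions for bounded Lipschitz forces, by modulated energy estimates. Their final model has several velocities at each point, one for each destination, and their simulations include singular repulsion, which their theory does not cover. This raises a basic question. Which macroscopic evolutions are limits of particles with Coulomb repulsion, once several velocities may be present at the same point?

We answer it for the Newtonian system
\begin{equation}\label{eq:particles}
\dot x_i=v_i,\qquad \dot v_i=-\sum_{j\ne i}m_j\nabla W(x_i-x_j),\qquad i=0,\dots,N,
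\end{equation}
on $\T^3=\R^3/\Z^3$. Here $m_i>0$ are small weights and $W$ has the singularity $1/|x|$. The system has no damping and no control, and it conserves the energy
\[
H=\frac12\sum_i m_i|v_i|^2+\frac12\sum_{i\ne j}m_im_jW(x_i-x_j).
\]
We pay particular attention to the weights
\begin{equation}\label{eq:weights}
m_0=\mu\ll\frac1N,\qquad m_1=\dots=m_N=\frac1N,
\end{equation}
for which we call particle $0$ the \emph{leader} and the others the \emph{followers}. The expected limit of the empirical measure $f^N=\sum_im_i\delta_{(x_i,v_i)}$ is a solution of the Vlasov--Poisson system
\begin{equation}\label{eq:VP}
\p_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla W*\rho,\qquad \rho=\int f\,\dd v .
\end{equation}

We prove two things. First, in the class of densities in $L^\infty_tL^q_x$, $q>3$, the limits of \eqref{eq:particles} are exactly the evolutions allowed by the balance of mass, momentum and energy. Second, a single leader produces all of them. Its weight, momentum and energy at time zero are negligible, and it obeys the same equation as the other particles. Depending on the direction in which it starts, the same randomly sampled followers track the characteristics of \eqref{eq:VP}, or come to rest, or form a density wave.

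These results do not settle propagation of chaos for \emph{identical} particles with independent data, which remains open in three dimensions. Our leader is much lighter than a follower, we give no quantitative bound on its weight, and its initial direction depends on the sample.

Section \ref{sec:main} contains the statements and a discussion of earlier work. In Section \ref{sec:leader} we construct exact trajectories that follow a prescribed ensemble of paths. Section \ref{sec:weak} proves the characterization of the limits, and Section \ref{sec:examples} gives examples. Appendix \ref{app:flight} treats one flight and one bounce of the leader.

\section{Mean-field limits of the Coulomb system}\label{sec:main}

We fix $T>0$ and make one assumption on the potential.
\begin{itemize}
\item[{\bf (A)}] $W$ is even and smooth on $\T^3\setminus\{0\}$, and $W(x)-|x|^{-1}$ extends smoothly to $x=0$.
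\end{itemize}
The main example is the periodic Coulomb potential, $-\Delta W=4\pi(\delta_0-1)$. After adding a constant, we have $W\ge0$ everywhere and $W\ge|x|^{-1}$ near $0$. By conservation of $H$, solutions of \eqref{eq:particles} with distinct initial positions are global.

For a measure $f$ on $\T^3\times\R^3$, its density, momentum and kinetic stress are
\[
\rho[f]=\int f\,\dd v,\qquad J[f]=\int vf\,\dd v,\qquad S[f]=\int v\otimes v\,f\,\dd v .
\]
We write $E[\rho]=-\nabla W*\rho$ and
\[
\calW(\rho)=\frac12\iint W(x-y)\,\rho(\dd x)\rho(\dd y),\qquad \calE[f]=\frac12\iint|v|^2f(\dd x\dd v)+\calW(\rho[f]).
\]
When $\calW(\rho)<\infty$, the force $\rho E[\rho]$ is the distribution
\[
\psi\mapsto-\frac12\iint\nabla W(x-y)\cdot(\psi(x)-\psi(y))\,\rho(\dd x)\rho(\dd y).
\]
Functions on $\T^3$ are identified with periodic functions on $\R^3$, and $\weakto$ denotes narrow convergence.

\begin{definition}\label{def:diss}
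Let $f_0$ be a probability measure with $\calE[f_0]<\infty$. A measurable family of probability measures $f(t)$, $0<t<T$, is a \emph{dissipative solution} with datum $f_0$ if there is a measurable family $R(t)$ of positive semidefinite matrix-valued measures on $\T^3$ such that
\begin{equation}\label{eq:balance}
\p_t\rho+\nabla\cdot J=0,\qquad \p_tJ+\nabla\cdot(S+R)=\rho E[\rho]
\end{equation}
in the sense of distributions, with initial values $\rho[f_0]$ and $J[f_0]$, and
\begin{equation}\label{eq:energy}
\calE[f(t)]+\frac12\tr R(t,\T^3)\le\calE[f_0]\qquad\text{for a.e. }t .
\end{equation}
\end{definition}

The definition imposes no evolution equation on the distribution of velocities. We always use the representative of $\rho$ that is narrowly continuous on $[0,T]$.

\begin{definition}
A sequence of solutions of \eqref{eq:particles} is \emph{well prepared} for $f_0$ if
\[
\max_im_i\to0,\qquad f^N(0)\weakto f_0,\qquad H\to\calE[f_0]<\infty\qquad\text{as }N\to\infty .
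\]
It \emph{converges to} $f$ if $f^N(t)\,\dd t\weakto f(t)\,\dd t$ and $\rho[f^N(t)]\weakto\rho[f(t)]$ for all $t\in[0,T]$.
\end{definition}

Our first theorem concerns evolutions carried by smooth paths. A \emph{regular ensemble} is a probability measure $P$ with compact support in $C^2([0,T];\T^3)$ under which the law of $\gamma(t)$ has a density bounded uniformly in $t$. We denote by $f_P(t)$ the law of $(\gamma(t),\dot\gamma(t))$.

\begin{theorem}[Steering by one leader]\label{thm:leader}
Assume {\bf (A)}. Let $P$ be a regular ensemble such that $f_P$ is a dissipative solution with datum $f_P(0)$, and let $\gamma_1,\gamma_2,\dots$ be independent with law $P$. Fix $\e>0$, a point $x_*\in\T^3$ and a nonempty open set $O\subset\Sp^2$. With probability tending to one as $N\to\infty$, the following holds.

For every sufficiently small $\mu>0$ there is $\omega\in O$ such that the solution of \eqref{eq:particles}--\eqref{eq:weights} with
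\[
(x_0,v_0)(0)=\big(x_*,\sqrt{2\e/\mu}\;\omega\big),\qquad (x_i,v_i)(0)=(\gamma_i(0),\dot\gamma_i(0)),\quad i=1,\dots,N,
\]
satisfies
\[
\max_{1\le i\le N}\|x_i-\gamma_i\|_{C^1([0,T])}\le\e .
\]
\end{theorem}

The followers thus start from independent data with law $f_P(0)$, and every one of them stays close to its prescribed path. The leader starts with kinetic energy $\e$ and momentum of size $\sqrt{2\e\mu}$.

\begin{theorem}[Characterization of the limits]\label{thm:class}
Assume {\bf (A)}.
\begin{itemize}
\item[(i)] Every sequence that is well prepared for $f_0$ has a subsequence converging to a dissipative solution with datum $f_0$.
\item[(ii)] Let $f$ be a dissipative solution with datum $f_0$ such that $\rho\in L^\infty(0,T;L^q(\T^3))$ for some $q>3$. Then $f$ is the limit of a sequence that is well prepared for $f_0$. The weights can be taken of the form \eqref{eq:weights}, with $N\mu\to0$ and with the initial kinetic energy of the leader tending to zero.
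\end{itemize}
\end{theorem}

\begin{remark}
Part (ii) does not cover more singular densities, such as charges concentrated on a surface. We do not know whether every dissipative solution of that kind is a limit.
\end{remark}

\begin{remark}
Since $O$ is arbitrary, the directions that lead to a given limit become dense in $\Sp^2$ as $\mu\to0$. They are very special nevertheless, and we make no claim about a leader with a typical direction.
\end{remark}

For Lipschitz forces, well-prepared sequences have a unique limit, which solves the Vlasov equation \cite{BH,Dob}. Hauray and Jabin \cite{HJ} treated forces of size $|x|^{-\alpha}$ with $\alpha<1$. For random data, the duality method of Bresch, Duerinckx and Jabin \cite{BDJ} covers square-integrable forces, and Duerinckx and Jabin \cite{DJ} extended it to the Coulomb force in two dimensions. In three dimensions, Nam and Nguyen \cite{NN} reach all sub-Coulomb forces in the presence of vanishing noise, and the Coulomb force has been treated with a cutoff \cite{LP,FP}. For the exact three-dimensional Coulomb dynamics, Duerinckx and Serfaty \cite[Appendix]{Ser} proved convergence to regular \emph{monokinetic} solutions. Their modulated energy argument underlies \cite{CC} and \cite{ACPS}.

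We are not aware of an earlier construction of exact repulsive Coulomb trajectories in three dimensions that converge to a general classical solution of \eqref{eq:VP} on a time interval of order one, nor of a description of the set of all limits. Solutions with defect measures, close to those of Definition \ref{def:diss}, were studied for the Euler--Poisson system in \cite{CDGS}. Theorem \ref{thm:class} is similar in spirit to the results of \cite{DS,SW} on incompressible flows, but our proof does not use convex integration.

The mechanism is as follows. A light particle of kinetic energy $e$ that shuttles between two followers at distance $L$ pushes them apart with mean force $2e/L$. It acts as a \emph{strut}. By sharing its time among several struts, some of which wind around the torus, it can exert any convex combination of such forces. A duality with monotone maps identifies the resulting set of forces as $N\to\infty$. It consists of the fields $-\nabla\cdot R$ with $R\ge0$ and $\tr R(\T^3)\le2e$, which is the structure of \eqref{eq:balance}--\eqref{eq:energy}. In particular, exchanging momentum between nearby followers requires almost no energy, and neither does cancelling their microscopic Coulomb forces. A degree argument then shows that any itinerary of bounces is realized by an exact trajectory.

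Several ingredients have precedents. The symbolic dynamics of a fast particle among Coulomb centers was developed in \cite{BM,Kn}. The idea that slow variables can be steered by switching between hyperbolic periodic orbits of a fast subsystem is due to Gelfreich and Turaev \cite{GT} and Br\"annstr\"om and Gelfreich \cite{BG}. Our degree argument is a form of the method of covering relations \cite{ZG}. The duality between stresses and one-sided Lipschitz maps appears in \cite{CW} and in the theory of trusses \cite{BGS}. For fixed $N$, Mertz, Nersesyan and Rissel \cite{MNR} steer a first-order singular system through one externally controlled particle. Here there is no external control, and the main point is that the energy available to the leader suffices uniformly in $N$.

\section{From an ensemble of paths to an exact trajectory}\label{sec:leader}

In this section we prove Theorem \ref{thm:leader}. We write $X=(x_1,\dots,x_N)$ for the configuration of the followers, and
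\[
F_i(X)=-\frac1N\sum_{j\ne i}\nabla W(x_i-x_j),\qquad
\calE_N(X,\dot X)=\frac1{2N}\sum_i|\dot x_i|^2+\frac1{2N^2}\sum_{i\ne j}W(x_i-x_j),
\]
where the sums run over the followers. A \emph{lift} of a particle is a point of $\R^3$ that projects to its position. We say that $X$ is in \emph{general position} if its points are distinct and no line through lifts of two different followers contains a third lift.

\subsection{Struts and the virial}

Let $\Psi$ be the set of smooth periodic vector fields such that
\begin{equation}\label{eq:onesided}
(\psi(y)-\psi(x))\cdot(y-x)\le|y-x|^2\qquad\text{for all }x,y\in\R^3 .
\end{equation}
Equivalently, the symmetric part of $\nabla\psi$ is at most the identity. Periodicity and \eqref{eq:onesided} imply
\begin{equation}\label{eq:osc}
|\psi(y)-\psi(x)|\le9 .
\end{equation}
Indeed, if $h=\psi(y)-\psi(x)\neq0$, choose a lift $z$ of $y-x$ within distance $1$ of $2h/|h|$. Then $|h|\le h\cdot z\le|z|^2\le9$.

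The \emph{virial} of a vector-valued distribution $G$ is $\Vir(G)=\sup_{\psi\in\Psi}\langle G,\psi\rangle$. It is subadditive and lower semicontinuous, and it is finite only if $G$ has zero mean. Moreover,
\begin{equation}\label{eq:virbounds}
\Vir(-\nabla\cdot R)\le\tr R(\T^3)\quad\text{if }R\ge0,\qquad
\Vir(G)\le9\|G\|_{L^1}\quad\text{if }\int G\,\dd x=0 .
\end{equation}

We need a discrete version. Let $Z_N=\{g\in(\R^3)^N:\sum_ig_i=0\}$, with the scalar product $\langle g,\psi\rangle=\frac1N\sum_ig_i\cdot\psi_i$. A \emph{strut} of $X$ is a triple $\sigma=(i,j,z)$, where $i\ne j$ and $z\in\R^3$ is a lift of $x_j-x_i$. We view it as a segment with tail $i$, head $j$, length $L=|z|$ and direction $n=z/L$. When $X$ moves, $z$ is followed by continuity. The force pattern $k_\sigma(X)\in Z_N$ of the strut is
\[
(k_\sigma)_j=\frac{Nn}L,\qquad (k_\sigma)_i=-\frac{Nn}L,\qquad (k_\sigma)_l=0\quad\text{for }l\ne i,j .
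\]
Let $\Psi(X)$ be the set of $\psi\in(\R^3)^N$ such that $\langle k_\sigma,\psi\rangle\le1$ for all struts. This is condition \eqref{eq:onesided} on the lifts of the followers, so \eqref{eq:osc} holds there. For $g\in Z_N$ we set
\[
\Vir_N(g,X)=\sup_{\psi\in\Psi(X)}\langle g,\psi\rangle\ge0 .
\]

\begin{lemma}\label{lem:hull}
If $\Vir_N(g,X)<1$, then $g$ lies in the interior, relative to $Z_N$, of the convex hull of finitely many $k_\sigma(X)$.
\end{lemma}

\begin{proof}
It suffices to show that $g$ is interior to the convex hull of all the $k_\sigma$. If it is not, there is $\psi\in Z_N\setminus\{0\}$ with $a:=\sup_\sigma\langle k_\sigma,\psi\rangle\le\langle g,\psi\rangle$. We have $a>0$, since otherwise all positive multiples of $\psi$ would belong to $\Psi(X)$, against \eqref{eq:osc}. Then $\psi/a\in\Psi(X)$ and $\langle g,\psi/a\rangle\ge1$, a contradiction.
\end{proof}

The next lemma is what makes the energy requirement independent of $N$. We use two facts about monotone subsets of $\R^3\times\R^3$; see \cite[Sections 1--2]{AA}. A monotone set whose domain has convex hull $\R^3$ has a monotone extension with domain $\R^3$. A monotone set is multivalued only over a Lebesgue null set.

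\begin{lemma}\label{lem:virial}
Let $X^N$ be configurations, $g^N\in Z_N$, and let $a_i^N\in\R^3$ be uniformly bounded. Suppose that
\[
\frac1N\sum_i|g_i^N-a_i^N|\to0,\qquad \frac1N\sum_i\delta_{(x_i^N,a_i^N)}\weakto\pi ,
\]
where the first marginal of $\pi$ is absolutely continuous. Then $G=\int a\,\pi(\cdot,\dd a)$ satisfies
\[
\limsup_{N\to\infty}\Vir_N(g^N,X^N)\le\Vir(G).
\]
\end{lemma}

\begin{proof}
Take $\psi^N\in\Psi(X^N)$ attaining the supremum up to $1/N$. Since $g^N\in Z_N$, we may assume that $\psi_1^N=0$. The points $(x,x-\psi_i^N)$, where $x$ runs over the lifts of $x_i^N$ and $1\le i\le N$, form a monotone set. Its domain has convex hull $\R^3$, so we can assign a value of $\psi^N$ to any further point without violating \eqref{eq:onesided}. By periodicity the same value can be assigned to all its integer translates. Repeating this finitely many times, we extend $\psi^N$ to a $1/N$-dense subset of $\T^3$. By \eqref{eq:osc}, $|\psi^N|\le9$.

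Along a subsequence realizing the upper limit, the graphs of $\psi^N$ converge in the Hausdorff distance to a compact set $\Gamma\subset\T^3\times\R^3$. It projects onto $\T^3$ and satisfies \eqref{eq:onesided}. Hence, outside a null set, $\Gamma$ is the graph of a bounded measurable field $\psi$. Every limit point of $\frac1N\sum_i\delta_{(x_i^N,a_i^N,\psi_i^N)}$ is carried by $\{(x,a,h):(x,h)\in\Gamma\}$ and has an absolutely continuous first marginal. Therefore
\[
\langle g^N,\psi^N\rangle=\langle a^N,\psi^N\rangle+o(1)\to\int\psi\cdot G\,\dd x .
\]
The mollifications of $\psi$ belong to $\Psi$ and converge to $\psi$ boundedly and almost everywhere. As $G\in L^1$, the last integral is at most $\Vir(G)$.
\end{proof}

\subsection{Estimates for the follower sector}

Let $P$ be a regular ensemble with density $\rho$ and field $E=E[\rho]$. Both $E$ and $\calE(t):=\calE[f_P(t)]$ are continuous. The force that must be added to the mean field to produce the paths of $P$ is
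\begin{equation}\label{eq:G}
G(t)=\int\big(\ddot\gamma(t)-E(t,\gamma(t))\big)\,\delta_{\gamma(t)}\,P(\dd\gamma)=\p_tJ+\nabla\cdot S-\rho E .
\end{equation}
If $f_P$ is dissipative, then $G(t)=-\nabla\cdot R(t)$ for a.e.\ $t$. By \eqref{eq:energy}, \eqref{eq:virbounds} and lower semicontinuity,
\begin{equation}\label{eq:budget}
\Vir(G(t))\le2\big(\calE(0)-\calE(t)\big)+\e\qquad\text{for all }t\in[0,T],
\end{equation}
even without the last term. We will prove the conclusion of Theorem \ref{thm:leader} under \eqref{eq:budget} alone, since this is needed in Section \ref{sec:weak}.

Independent paths have a few encounters at distance of order $1/N$, whose forces the leader could not cancel. We first remove them.

\begin{lemma}\label{lem:paths}
Assume \eqref{eq:budget}, and let $\gamma_i$ be independent with law $P$. On an enlarged probability space there are $C^2$ paths $\bar X=(\bar x_1,\dots,\bar x_N)$, with the same initial positions and velocities as the $\gamma_i$, such that $\sum_i\ddot{\bar x}_i=0$ and, almost surely, $\bar X(t)$ is in general position for all $t$. Moreover, in probability,
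\[
\max_i\|\bar x_i-\gamma_i\|_{C^2}+\sup_t\frac1N\sum_i\big|F_i(\bar X)-E(t,\bar x_i)\big|+\sup_t\big|\calE_N(\bar X,\dot{\bar X})-\calE(t)\big|\to0 .
\]
\end{lemma}

\begin{proof}
Put $c=1/30$, $b=N^{-1+c}$ and $t_0=N^{-3c}$, and let $B$ be the ball of radius $N^{-c}$ centered at $0$. We consider the paths $\gamma_i(t)+t^2y_i$. Given all the $\gamma_i$, we choose $y_1,y_2,\dots$ successively. Each $y_i$ is uniform on the set of $y\in B$ for which the $i$th path stays at distance at least $b$ from the previous ones on $[t_0,T]$.

The speeds are bounded, so we may divide time into steps of length $b$. In one step, one previous path excludes a volume at most $C(b/t_0^2)^3$. The excluded fraction of $B$ is thus at most
\[
CNb^2t_0^{-6}N^{3c}=CN^{-7/30}\le\tfrac12
\]
for large $N$. Consequently, given the $\gamma_i$, any $l$ of the $y_i$ have a joint density at most $2^l$ times the uniform one. Since the $\gamma_i(t)$ are independent with bounded densities, the positions at time $t$ of any four or fewer paths have a joint density bounded by a constant.

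The expected number of pairs that come within distance $b$ during $[0,t_0]$ is at most $CN^2b^3(1+t_0/b)\le CN^{-c}$. With probability tending to one, all pairs therefore stay at distance at least $b$ on $[0,T]$.

Let $n_\varrho(t)$ be the number of pairs at distance at most $\varrho$. The density bound gives $\mathbb E\,n_\varrho(t)^2\le C(N^4\varrho^6+N^2\varrho^3)$. We apply this with $C\varrho$ in place of $\varrho$ on a time grid of mesh $\varrho$. Markov's inequality yields
\[
\mathbb P\Big(\sup_tn_\varrho(t)>N^2\varrho^{2+c/2}\Big)\le C\varrho^{1-c}+CN^{-2}\varrho^{-2-c}.
\]
We sum over dyadic $\varrho\in[b,2r]$. For fixed $r>0$, outside an event of probability $Cr^{1-c}+o(1)$,
\begin{equation}\label{eq:near}
\sup_t\frac1{N^2}\sum_{i\ne j,\ |x_i-x_j|\le r}|x_i-x_j|^{-2}\le Cr^{c/2},
\end{equation}
where $x_i=\gamma_i+t^2y_i$.

Almost surely, $\frac1N\sum_i\delta_{\gamma_i}\weakto P$ on a compact subset of $C^2$. Hence the parts of the force and of the energy that come from a continuous truncation of $\nabla W$ and $W$ at distance $r$ converge uniformly. The remaining parts are controlled by \eqref{eq:near} for the particles, and by $Cr$ for the bounded density $\rho$. Letting $r\to0$ gives the convergence of forces and energies.

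By \eqref{eq:budget}, $G$ has zero mean, and so does $\rho E$. Thus $\frac1N\sum_i\ddot x_i\to0$ uniformly. We set $\bar x_i=x_i+\xi$, where $\ddot\xi=-\frac1N\sum_i\ddot x_i$ and $\xi(0)=\dot\xi(0)=0$. This does not change relative positions.

Finally, $\bar X(0)$ is almost surely in general position. At a time $t>0$, a coincidence or a forbidden alignment of given lifts confines one of the vectors $t^2y_i$ to a line determined by $t$ and the other paths. As $t$ varies, these lines sweep a null subset of $\R^3$. There are countably many choices of lifts, and the law of $(y_1,\dots,y_N)$ is absolutely continuous. This proves the lemma.
\end{proof}

\subsection{Estimates for the leader sector}

We now fix $N$ and let $\mu\to0$.

\begin{proposition}\label{prop:shadow}
Let $\bar X\in C^2([0,T];(\T^3)^N)$ be in general position at all times, with $\sum_i\ddot{\bar x}_i=0$. Let $\e>0$, and define
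\[
e(X,\dot X)=\e+\calE_N(\bar X(0),\dot{\bar X}(0))-\calE_N(X,\dot X).
\]
Suppose that
\begin{equation}\label{eq:budgetN}
\Vir_N\big(\ddot{\bar X}-F(\bar X),\bar X\big)<2e(\bar X,\dot{\bar X})\qquad\text{on }[0,T],
\end{equation}
and that $(x_*,\bar X(0))$, viewed as a configuration of $N+1$ points, is in general position. Let $O\subset\Sp^2$ be open and nonempty, and let $\e'>0$. Then for all small $\mu$ there is $\omega\in O$ such that the solution of \eqref{eq:particles}--\eqref{eq:weights} starting from $(x_*,\sqrt{2\e/\mu}\,\omega)$ and $(\bar X(0),\dot{\bar X}(0))$ satisfies $\|X-\bar X\|_{C^1}\le\e'$.
\end{proposition}

\begin{proof}
\emph{Step 1: Reduction to one strut at a time.}
By \eqref{eq:budgetN} and Lemma \ref{lem:hull}, at each time $(\ddot{\bar X}-F(\bar X))/(2e)$ is interior to the convex hull of finitely many $k_\sigma$. The same struts work at nearby times, with continuous weights. By compactness, $[0,T]$ splits into finitely many intervals, on each of which
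\[
\ddot{\bar X}=F(\bar X)+2e(\bar X,\dot{\bar X})\sum_\sigma\lambda_\sigma(t)\,k_\sigma(\bar X),\qquad \lambda_\sigma\ge0,\quad\sum_\sigma\lambda_\sigma=1,
\]
with a finite sum. Let $\Lambda\ge2$ exceed the lengths of all these struts by at least $1$.

General position and compactness give $\kappa>0$ and a compact neighborhood $\calN$ of $\bar X([0,T])$ in which:
\begin{itemize}
\item distinct followers are at distance at least $\kappa$;
\item every strut of length at most $\Lambda$ stays at distance at least $\kappa$ from all lifts other than its two ends;
\item if one such strut begins where another ends, their directions differ by at least $\kappa$.
\end{itemize}

We replace the $\lambda_\sigma$ by indicator functions of finite unions of intervals, which sum to $1$ and converge weakly-$*$ to the $\lambda_\sigma$. The vector fields involved are smooth near the reference trajectory. By Gr\"onwall's lemma, the corresponding solutions converge to $\bar X$ in $C^1$. We thus obtain a path $\tilde X$ in the interior of $\calN$, with the initial data of $\bar X$, with $e>0$, and with $\|\tilde X-\bar X\|_{C^1}\le\e'/2$. It consists of finitely many \emph{phases}. In each of them, for a single strut $\sigma$,
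\begin{equation}\label{eq:averaged}
\ddot X=F(X)+2e(X,\dot X)\,k_\sigma(X).
\end{equation}
We prolong the last phase slightly beyond $T$.

\emph{Step 2: The itinerary.}
Put $V=\mu^{-1/2}$. In each phase we use the clock $\dd\vartheta=\sqrt{2e}\,\dd t/L$, where $L$ is the length of the strut. For $Y=(t,X,\dot X)$, equation \eqref{eq:averaged} becomes
\begin{equation}\label{eq:clock}
\frac{\dd Y}{\dd\vartheta}=\frac L{\sqrt{2e}}\big(1,\ \dot X,\ F+2e\,k_\sigma\big).
\end{equation}
Let $\vartheta_p$ be the duration of phase $p$ in this clock.

The directions from $x_*$ to the lifts of $\bar x_1(0)$ are dense in $\Sp^2$. We choose one in $O$, and the first flight of the leader is along the corresponding segment. After enlarging $\Lambda$ and shrinking $\kappa$ and $\calN$ at the start of the proof, this segment has the separation properties listed above. Then, for each phase $p$ in turn, we prescribe
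\begin{itemize}
\item one flight along a strut of length less than $1$ to the tail of the strut of that phase, omitted if the leader is already at that follower;
\item $\lfloor V\vartheta_p/2\rfloor$ round trips along the strut of that phase.
\end{itemize}
We number the flights by $k=1,\dots,k_*$, where $k_*=O(V)$. Let $\tilde Y_k$ be the reference state at clock value $\min\{(k-1)/V,\sum_p\vartheta_p\}$, and let $\nu_k$ be the direction of the $k$th segment in that state. For small $\mu$,
\begin{equation}\label{eq:turn}
|\nu_{k+1}-\nu_k|\ge\kappa/2 .
\end{equation}

For $\nu\in\Sp^2$ and $\beta\perp\nu$, let
\begin{equation}\label{eq:Ruth}
\calR_\nu(\beta)=\frac{2\beta+(|\beta|^2-1)\nu}{1+|\beta|^2}.
\end{equation}
This is the inverse stereographic projection, a diffeomorphism of $\nu^\perp$ onto $\Sp^2\setminus\{\nu\}$. We fix $\delta>0$ much smaller than $\kappa/\Lambda$, and such that the cap of radius $\delta$ about $\nu_1$ lies in $O$. We fix $M$ such that $|\calR_\nu(\beta)-\nu|\ge\kappa/4$ implies $|\beta|\le M/2$.

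We use the terminology of Appendix \ref{app:flight}. A flight begins with a \emph{launch} and ends at an \emph{entry} time, at which the scaled impact vector $\beta$ is defined. If $|\beta|\le M$, we call the flight a \emph{hit}. It is then followed by a bounce, whose \emph{exit} time is the launch time of the next flight. All error terms below are uniform in $k$ and in the trajectory.

\emph{Step 3: Averaging.}
Suppose that a trajectory has been launched along the first $k-1$ segments and that all these flights were hits. We claim that its state $Y_k$ at the last exit time satisfies
\begin{equation}\label{eq:avg}
Y_k=\tilde Y_k+o(1),\qquad |v_0|=V\sqrt{2e(X,\dot X)}\,(1+o(1)).
\end{equation}

We argue by induction, so that the earlier states are close to the reference path and Lemmas \ref{lem:flight} and \ref{lem:bounce} apply. The second relation follows from conservation of $H$, because the interaction energy of the leader is $o(1)$ at launch and exit times.

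By Lemma \ref{lem:flight}, a hit is launched in the direction of its strut, up to $o(1)$. Consider a round trip along $\sigma$ that is followed by another hit along $\sigma$. Both bounces reverse the velocity of the leader, up to a relative error $o(1)$. The round trip lasts $2L/(V\sqrt{2e})+o(1/V)$. The leader changes the velocities of the head and the tail by
\[
\pm2N\mu|v_0|\,n+o(1/V)=\pm\frac{2N\sqrt{2e}}V\,n+o(1/V),
\]
and those of the other followers by $o(1/V)$. The state therefore changes by
\[
\frac2V\,\frac L{\sqrt{2e}}\big(1,\ \dot X,\ F+2e\,k_\sigma\big)+o(1/V).
\]
This is a consistent Euler step of size $2/V$ for \eqref{eq:clock}. The flights that do not belong to such a round trip are bounded in number, and each changes $Y$ by $O(1/V)$. There are $O(V)$ steps in total, so the discrete Gr\"onwall inequality proves \eqref{eq:avg}.

\emph{Step 4: The degree argument.}
The parameter is the initial direction $u$ of the leader. Let $\omega_k(u)$ be its direction at the start of flight $k$, and let $\Pi_k$ be the orthogonal projection onto $\nu_k^\perp$. We construct open sets $U_1\supset U_2\supset\cdots$ in the cap $U_1=\{|u-\nu_1|<\delta\}$ such that:
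\begin{itemize}
\item[(a)] for $u\in\overline{U_k}$, the first $k-1$ flights are hits, and the state at the start of flight $k$ depends continuously on $u$;
\item[(b)] $|\omega_k-\nu_k|\le\delta$ on $\overline{U_k}$, with equality on $\p U_k$;
\item[(c)] the Brouwer degree $\deg(\Pi_k\omega_k,U_k,0)$ is nonzero.
\end{itemize}
These hold for $k=1$. Assume that they hold for some $k<k_*$. By \eqref{eq:avg} and (b), every $u\in\overline{U_k}$ gives a launch along the $k$th segment, whose actual direction is $\nu_k+o(1)$. By Lemma \ref{lem:flight}, the impact vector $z^\perp$ is continuous on $\overline{U_k}$, and
\[
\Pi_kz^\perp=L\,(\nu_k\cdot\omega_k)\,\Pi_k\omega_k+o(1).
\]
The vector $\beta$ is a positive multiple of $z^\perp$, with a factor of order $V^2$. Hence $|\Pi_k\beta|\ge cV^2$ on $\p U_k$, and $\deg(\Pi_k\beta,U_k,y)\ne0$ for every $|y|\le M/2$.

Let $D\subset\nu_k^\perp$ be the preimage under $\calR_{\nu_k}$ of the open cap $\{|\omega-\nu_{k+1}|<2\delta\}$. By \eqref{eq:turn}, it is contained in the disk of radius $M/2$. Put
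\[
U'=\{u\in U_k:\Pi_k\beta(u)\in D\}.
\]
Then $\overline{U'}\subset U_k$, the map $\Pi_k\beta$ sends $\p U'$ into $\p D$, and by excision it has nonzero degree on $U'$ over the points of $D$.

The vector $\beta$ is orthogonal to a direction within $2\delta$ of $\nu_k$, so $|\beta|\le2|\Pi_k\beta|\le M$ on $\overline{U'}$. All these flights are hits, and in particular $\omega_k=\nu_k+o(1)$ on $\overline{U'}$. Lemma \ref{lem:bounce} shows that the state at the exit time is continuous on $\overline{U'}$, and that
\[
\omega_{k+1}=\calR_{\nu_k}(\Pi_k\beta)+o(1).
\]
The map $\Pi_{k+1}\calR_{\nu_k}$ is a diffeomorphism of $\overline D$ onto a disk centered at $0$ of radius at least $\delta$. Thus $\deg(\Pi_{k+1}\omega_{k+1},U',0)\ne0$. On $\p U'$ we have $|\omega_{k+1}-\nu_{k+1}|=2\delta+o(1)$. By excision, the set
\[
U_{k+1}=\{u\in U':|\omega_{k+1}(u)-\nu_{k+1}|<\delta\}
\]
satisfies (a)--(c).

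In particular $U_{k_*}$ is nonempty, and we take $\omega\in U_{k_*}$. By \eqref{eq:avg}, the last launch occurs after time $T$. Between two launches, $Y$ varies by $O(1/V)$. Hence $\|X-\tilde X\|_{C^1([0,T])}=o(1)$, which proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:leader}: Steering by one leader}\label{ssec:proof}

Assume \eqref{eq:budget}. Let $\bar X$ be given by Lemma \ref{lem:paths}, and put $g^N=\ddot{\bar X}-F(\bar X)\in Z_N$. We show that \eqref{eq:budgetN} holds with probability tending to one.

Every subsequence has a further subsequence along which the convergence in Lemma \ref{lem:paths} is almost sure. Fix an outcome for which it holds and for which $\frac1N\sum_i\delta_{\gamma_i}\weakto P$. If \eqref{eq:budgetN} failed for infinitely many $N$, it would fail at times $t_N$, and we may assume that $t_N\to t$. Apply Lemma \ref{lem:virial} with
\[
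a_i^N=\ddot\gamma_i(t_N)-E(t_N,\gamma_i(t_N)).
\]
The limit force is $G(t)$ from \eqref{eq:G}. We obtain
\[
2\big(\e+\calE(0)-\calE(t)\big)\le\limsup_{N\to\infty}\Vir_N\big(g^N(t_N),\bar X(t_N)\big)\le\Vir(G(t)),
\]
which contradicts \eqref{eq:budget}.

So, with probability tending to one, \eqref{eq:budgetN} holds and $\max_i\|\bar x_i-\gamma_i\|_{C^1}\le\e/2$. The configuration $(x_*,\bar X(0))$ is almost surely in general position. Proposition \ref{prop:shadow}, with $\e'$ small enough, completes the proof. \qed

\section{From particle systems to dissipative solutions and back}\label{sec:weak}

\subsection{Compactness}

\begin{proof}[Proof of Theorem \ref{thm:class} (i)]
Write $\rho^N,J^N,S^N$ for the moments of $f^N$. Since $W\ge0$, the kinetic energy is bounded. Along a subsequence, $f^N\dd t\weakto f\,\dd t$, and the equicontinuous curves $\rho^N$ converge narrowly to $\rho=\rho[f]$, uniformly in time. The bound on the second moments gives $J^N\to J[f]$, $J^N(0)\to J[f_0]$ and $S^N\to S[f]+R_1$ in the sense of measures, with $R_1\ge0$. The continuity equation passes to the limit.

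For every $A>0$,
\[
\frac12\iint\min\{W,A\}\,\dd\rho^N\dd\rho^N\le H+A\sum_im_i^2 .
\]
Since $\sum_im_i^2\to0$, we have $\calW(\rho(t))\le\calE[f_0]$. In particular, $\rho(t)$ has no atoms.

For a smooth test field $\psi(t,x)$,
\[
\frac{\dd}{\dd t}\langle J^N,\psi\rangle=\langle J^N,\p_t\psi\rangle+\langle S^N,\nabla\psi\rangle-\frac12\sum_{i\ne j}m_im_j\nabla W(x_i-x_j)\cdot(\psi(x_i)-\psi(x_j)).
\]
Let $0\le\zeta_r\le1$ be a smooth even cutoff, equal to $1$ on $B_r$ and supported in $B_{2r}$. We split the last sum by means of $\zeta_r$ and $1-\zeta_r$. For $z=x_i-x_j\in B_{2r}$,
\[
-\nabla W(z)\cdot(\psi(x_i)-\psi(x_j))=\int_0^1\frac{z\otimes z}{|z|^3}:\nabla\psi(x_j+\theta z)\,\dd\theta+O(r).
\]
The part with $\zeta_r$ thus equals $\langle\Sigma_r^N,\nabla\psi\rangle+O(r)$, where $\Sigma_r^N$ is a positive semidefinite measure with total trace
\[
\frac12\sum_{i\ne j}m_im_j\frac{\zeta_r(x_i-x_j)}{|x_i-x_j|}.
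\]
As $W\ge|x|^{-1}$ near $0$,
\[
\frac12\tr S^N(\T^3)+\tr\Sigma_r^N(\T^3)+\frac12\iint(1-\zeta_r)W\,\dd\rho^N\dd\rho^N\le H .
\]
The terms with $1-\zeta_r$ have continuous kernels and pass to the limit. We let $N\to\infty$ and then $r\to0$ along subsequences, so that $\Sigma_r^N\to\Sigma_r\to\Sigma\ge0$. By dominated convergence, the far parts tend to $\rho E[\rho]$ and $\calW(\rho)$. Hence \eqref{eq:balance} and \eqref{eq:energy} hold with $R=R_1+\Sigma$.
\end{proof}

\subsection{Approximation by regular ensembles}

\begin{lemma}\label{lem:approx}
Let $f$ be as in Theorem \ref{thm:class} (ii). There are regular ensembles $P_l$, satisfying \eqref{eq:budget} with constants $\e_l\to0$, such that $g_l=f_{P_l}$ obeys
\[
g_l\,\dd t\weakto f\,\dd t,\qquad g_l(0)\weakto f_0,\qquad\calE[g_l(0)]\to\calE[f_0],
\]
and $\rho[g_l(t)]\weakto\rho(t)$ uniformly in $t$.
\end{lemma}

\begin{proof}
The kernel $\nabla W$ belongs to $L^{q'}$, because $q'<3/2$. The curve $\rho$ is bounded and weakly continuous in $L^q$. Therefore $E=E[\rho]$ is continuous on $[0,T]\times\T^3$, and $\calW(\rho(t))$ is continuous in $t$.

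\emph{Step 1: Smoothing in $(t,x)$.}
For $t\ge0$ put $A(t)=\rho(t)E(t)$. For $t<0$, let $f(t)$ be the image of $f_0$ under
\[
(x,v)\mapsto\big(x+tv+\tfrac12t^2E(0,x),\ v+tE(0,x)\big).
\]
Let $A(t)$ be the image of $E(0,x)f_0$ under the first component of this map, and set $R(t)=0$. Then
\[
\p_t\rho+\nabla\cdot J=0,\qquad\p_tJ+\nabla\cdot(S+R)=A\qquad\text{on }(-1,T).
\]
The measures $\rho(t)$ and $A(t)$ are narrowly continuous, $A(t)$ has zero mean, and the kinetic energy is left continuous at $t=0$.

Convolve $f$, $R$ and $A$ with a mollifier of width $\eta$ in $x$ and a mollifier supported in $(0,\tau)$ in $t$. Call the results $h$, $\tilde R$ and $\tilde A$. They satisfy the same linear equations on $[0,T]$. For fixed $\eta$ and $\tau\to0$, $\rho[h]$ and $\tilde A$ converge uniformly to the spatial mollifications of $\rho$ and $\rho E$. Choose $\tau$ small enough in terms of $\eta$. The uniform continuity of $E$ and inequality \eqref{eq:energy} then give, uniformly in $t\in[0,T]$ as $\eta\to0$,
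\begin{equation}\label{eq:h}
\big\|\tilde A-\rho[h]E[\rho[h]]\big\|_{L^1_x}=o(1),\qquad
\calE[h(t)]+\frac12\int\tr\tilde R(t)\,\dd x\le\calE[f_0]+o(1).
\end{equation}
Only negative times contribute to $h(0)$, so $h(0)\weakto f_0$ and $\calE[h(0)]\to\calE[f_0]$.

\emph{Step 2: Smoothing in $v$.}
Fix $\eta$ and $\tau$, and let $K$ be large. We choose three smooth, radial, compactly supported probability densities in $v$. The first, $\zeta$, is supported in $B_1$. The second is $\zeta_K=K^3\zeta(K\cdot)$. The third, $\phi_K$, is positive on $\overline B_{K+2}$, is bounded below on $B_1$ uniformly in $K$, and has second moment bounded uniformly in $K$. Define
\[
g=(1-\eta)\big(\mathbf 1_{|v|\le K}h\big)*_v\zeta_K+\eta\,\phi_K(v)+\zeta(v)\big(\alpha(t,x)+\mathbf b(t,x)\cdot v\big),
\]
where $\alpha$ and $\mathbf b$ are determined by
\[
\rho[g]=(1-\eta)\rho[h]+\eta,\qquad J[g]=(1-\eta)J[h].
\]
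The measures $h(t,x,\cdot)$ and their first $(t,x)$-derivatives are dominated by one fixed measure with finite second moment. Hence, as $K\to\infty$, $\alpha$ and $\mathbf b$ tend to zero in $C^1$, and so does $S[g]-(1-\eta)S[h]-\eta S[\phi_K]$. For large $K$, the function $g$ is smooth, nonnegative, and positive for $|v|\le K+2$.

The function $(\p_t+v\cdot\nabla_x)g$ is supported in $|v|\le K+1$. Its integral in $v$ vanishes, by the continuity equation. Solving a divergence equation in $B_{K+2}$ with Bogovski\u\i's operator, we find a smooth field $a(t,x,v)$, compactly supported in $|v|<K+2$, such that
\[
\p_tg+v\cdot\nabla_xg+\nabla_v\cdot(ag)=0 .
\]
Let $P$ be the law of the solution of $\ddot\gamma=a(t,\gamma,\dot\gamma)$ with initial law $g(0)$. It is a regular ensemble, and $f_P=g$.

\emph{Step 3: The virial.}
Take $K$ large enough in terms of $\eta$ and $\tau$. By \eqref{eq:G} and \eqref{eq:h},
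\[
G=-(1-\eta)\nabla\cdot\tilde R+G',
\]
where $G'$ has zero mean and $\sup_t\|G'\|_{L^1}=o(1)$ as $\eta\to0$. Also $\calE[g(t)]=\calE[h(t)]+o(1)$, uniformly in $t$. Now \eqref{eq:virbounds} and \eqref{eq:h} give
\[
\Vir(G(t))\le\int\tr\tilde R(t)\,\dd x+o(1)\le2\big(\calE[g(0)]-\calE[g(t)]\big)+o(1).
\]
The stated convergences follow from the construction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:class} (ii): Convergence toward a dissipative solution}

Let $P_l$ and $\e_l$ be as in Lemma \ref{lem:approx}. Section \ref{ssec:proof} used only \eqref{eq:budget}, so the conclusion of Theorem \ref{thm:leader} holds for $P_l$ with $\e=\e_l$. By the law of large numbers, the empirical measure of the sampled paths converges to $P_l$, and the initial energy of the followers converges in probability to $\calE[g_l(0)]$.

For each $l$ and all large $N$, we can therefore choose a sample, a weight $\mu\le N^{-2}$ and a direction $\omega$ with the following properties. The resulting $f^N$ is within $\e_l+1/l$ of $g_l$ in the bounded Lipschitz distance, uniformly in time, and $|H-\calE[g_l(0)]|\le\e_l+1/l$. Letting $l\to\infty$ slowly with $N$, we obtain a well-prepared sequence that converges to $f$. \qed

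\section{Examples}\label{sec:examples}

Throughout this section, $W$ is the periodic Coulomb potential.

\subsection{The Vlasov--Poisson system}
Let $f_0\in C^1_c(\T^3\times\R^3)$ be a probability density. Then \eqref{eq:VP} has a global classical solution, with bounded velocity support on bounded time intervals \cite{BR}. Its characteristics form a regular ensemble, with $R=0$ and constant energy. Theorem \ref{thm:leader} applies for every $T$. After one leader of arbitrarily small weight and energy has been added to an independent sample from $f_0$, all followers stay uniformly close to their Vlasov characteristics.

\subsection{Collisional and fluid equations}
Add to the right-hand side of \eqref{eq:VP} any term that conserves mass and momentum locally and does not increase the total energy. The solutions are then dissipative, with $R=0$. This includes classical solutions of the Vlasov--Poisson--Boltzmann and Vlasov--Poisson--Landau systems.

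Likewise, take a weak solution $(\rho,u,\theta)$ of the compressible Euler--Poisson system for a monatomic gas, with or without shocks, whose total energy does not exceed its initial value. The local Maxwellian built on it is a dissipative solution, with $S=\rho u\otimes u+\rho\theta I$ and $R=0$. By Theorem \ref{thm:class} (ii), each of these solutions with bounded density is a limit of exact Coulomb trajectories.

\subsection{Two streams}
Let $x$ be uniform on $\T^3$, and let $v=\pm e_1$ with equal probabilities, independently of $x$. This state is a stationary solution of \eqref{eq:VP} made of two cold streams. Take $\lambda\in C^2([0,T])$ with $\lambda(0)=0$, $\dot\lambda(0)=1$ and $|\dot\lambda|\le1$, and let $\gamma(t)=x+\lambda(t)v$. Then $\rho=1$, $J=0$, $S$ does not depend on $x$, and the energy never exceeds its initial value. So this ensemble is dissipative. The leader can stop every follower, or send each one back to its starting point.

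Suppose that the followers are at rest from some time on. The right-hand side of \eqref{eq:budget} is then $1+\e$. By \eqref{eq:virbounds}, we may next displace them by $s(t)\xi(x)$, where $\xi$ is any smooth field with zero mean and $s$ is small in $C^2$. Thus the density can leave the uniform state.

In these examples the modulated kinetic energy of the followers relative to the two streams vanishes initially, and later it is of order one. Estimates of the type proved in \cite[Theorem 2.3]{ACPS} for Lipschitz forces therefore cannot hold for \eqref{eq:particles} with general weights. In fact, the restriction to monokinetic solutions in \cite{Ser} is necessary for uniqueness of the limit in this setting.

\begin{corollary}
Let $f$ be a dissipative solution with datum $f_0$ and with $\rho\in L^\infty(0,T;L^q)$, $q>3$. If every sequence that is well prepared for $f_0$ converges to $f$, then $f(t)$ is monokinetic for a.e.\ $t$.
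\end{corollary}

\begin{proof}
Write $J=\rho u$. The family $\rho(\dd x)\,\delta_{u(x)}(\dd v)$ is a dissipative solution with the same datum and with defect $R+S-\rho u\otimes u\ge0$. It is a limit by Theorem \ref{thm:class} (ii), so it equals $f$.
\end{proof}

\appendix

\section{One flight and one bounce}\label{app:flight}

We use the setting of Proposition \ref{prop:shadow}, with $N$ fixed, $V=\mu^{-1/2}\to\infty$ and $r=V^{-1/2}$. Constants do not depend on $\mu$. Since $H$ is bounded, the followers have bounded speeds and $|v_0|\le CV$ at all times.

A \emph{launch} along a strut of length $L\le\Lambda$ and direction $n$ is a state with the following properties:
\begin{itemize}
\item $X\in\calN$ and $|v_0|\ge cV$;
\item the leader is at distance $2r$ from the tail, and $v_0$ makes an angle at most $\pi/4$ with the outward radial direction;
\item $\omega=v_0/|v_0|$ satisfies $|\omega-n|\le2\delta$.
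\end{itemize}
For the first flight, the tail is the point $x_*$, which exerts no force, and the second condition is replaced by $x_0=x_*$.

Let $z$ be the position of the leader relative to the head of the strut, and put $w=\dot z$ and $\hat w=w/|w|$. The \emph{entry} time is the first time at which $z\cdot\hat w=-r$. At that time we write
\[
z=-r\hat w+z^\perp,\qquad\beta=\frac{|w|^2z^\perp}{\varkappa},\qquad\varkappa=\frac1N+\mu .
\]

\begin{lemma}\label{lem:flight}
The entry time exists and depends continuously on the launch state. The flight lasts $L(n\cdot\omega)/|v_0|+o(1/V)$. During the flight, $v_0$ changes by $o(1)$, and the force of the leader changes the velocity of each follower by $o(1/V)$. At the entry time,
\[
z^\perp=-L\big(n-(n\cdot\omega)\omega\big)+o(1).
\]
\end{lemma}

\begin{proof}
Start the clock at the launch. We work before the entry time, for as long as $t\le C/V$ and $v_0$ has changed by at most $1$. The followers move by $O(1/V)$. As $\delta\ll\kappa/\Lambda$, the leader stays at distance at least $\kappa/2$ from all lifts other than the tail and the head. Its distance from the tail is at least $r+cVt$, and its distance from the head is at least $-z\cdot\hat w\ge r$.

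It follows that $|\dot w|\le Cr^{-2}=CV$, and hence
\[
\frac{\dd}{\dd t}(z\cdot\hat w)=|w|+O\big(|\dot w|/|w|\big)=|w|+O(1).
\]
The time integrals of the inverse squared distances to the tail and to the head are thus $O(1/(rV))$. So $v_0$ changes by $O(V^{-1/2})$, which closes the bootstrap, and the entry occurs transversally. The impulse given to a follower is $O(\mu V^{-1/2})$. The two formulas follow, since the relative motion is a straight line up to $o(1)$.
\end{proof}

\begin{lemma}\label{lem:bounce}
Suppose that $|\beta|\le M$ at the entry time. Then $|z|$ reaches $2r$ after a time $O(r/V)$. This \emph{exit} time depends continuously on the entry state. At the exit time, $v_0$ makes an angle $o(1)$ with $z$, the speed $|v_0|$ has changed by a factor $1+o(1)$, and
\[
\frac{v_0}{|v_0|}=\calR_{\hat w}(\beta)+o(1),
\]
where $\hat w$ is taken at the entry time. During the bounce, the velocity of the head changes by $-N\mu\,\Delta v_0+o(1/V)$, where $\Delta v_0$ is the change in $v_0$ so far. The velocities of the other followers change by $o(1/V)$.
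\end{lemma}

\begin{proof}
In this proof, $w$ denotes the relative velocity at the entry time. At that time $|z^\perp|=O(V^{-2})$, so $|z|=r(1+o(1))$. For a time at most $1/V$, and for as long as $|z|\le2r$,
\[
\ddot z=\varkappa\frac z{|z|^3}+O(1).
\]
The quantity $\frac12|\dot z|^2+\varkappa/|z|$ has derivative $O(V)$, and so it equals $\frac12|w|^2(1+o(1))$. Consequently
\[
\frac{\dd^2}{\dd t^2}\frac{|z|^2}2=|\dot z|^2+\frac\varkappa{|z|}+O(r)\ge cV^2 .
\]
The exit therefore occurs within a time $O(r/V)$, with $|\dot z|=|w|(1+o(1))$.

The scaled angular momentum and the Runge--Lenz vector,
\[
\ell=\frac{|w|}\varkappa\,z\times\dot z,\qquad \mathbf A=\frac1\varkappa\,\dot z\times(z\times\dot z)+\frac z{|z|},
\]
are conserved by the unperturbed Coulomb motion. Here their derivatives are $O(rV)$, so they change by $O(r^2)$. At the entry time, $\ell=\beta\times\hat w$ and $\mathbf A=\beta-\hat w+o(1)$.

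At the exit time, $|z\times\dot z|=O(1/V)$, which is much smaller than $|z||\dot z|$. Thus $\dot z$ is radial up to an angle $o(1)$, and the exit is transversal. The direction $\omega^+$ of $\dot z$ satisfies
\[
\omega^++\omega^+\times(\beta\times\hat w)=\beta-\hat w+o(1).
\]
The linear map on the left is the identity plus a skew-symmetric map, so its inverse has norm at most $1$. Direct substitution shows that \eqref{eq:Ruth}, with $\nu=\hat w$, solves this equation without the error term. Since $v_0=\dot z+O(1)$, the formula for the outgoing direction follows.

Finally, the mutual forces of the leader and the head $j$ cancel in $\frac1Nv_j+\mu v_0$. All other forces are bounded and act for a time $O(r/V)=o(1/V)$. This gives the last two statements.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} G. Alberti and L. Ambrosio, A geometrical approach to monotone functions in $\R^n$, Math. Z. 230 (1999), 259--316.

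\bibitem{ACPS} G. Albi, Y.-P. Choi, M. Piu and S. Song, Micro-macro and macro-macro limits for controlled leader-follower systems, arXiv:2508.04020.

\bibitem{BR} J. Batt and G. Rein, Global classical solutions of the periodic Vlasov--Poisson system in three dimensions, C. R. Acad. Sci. Paris S\'er. I 313 (1991), 411--416.

\bibitem{BM} S. V. Bolotin and R. S. MacKay, Periodic and chaotic trajectories of the second species for the $n$-centre problem, Celestial Mech. Dynam. Astronom. 77 (2000), 49--75.

\bibitem{BGS} G. Bouchitt\'e, W. Gangbo and P. Seppecher, Michell trusses and lines of principal action, Math. Models Methods Appl. Sci. 18 (2008), 1571--1603.

\bibitem{BG} N. Br\"annstr\"om and V. Gelfreich, Drift of slow variables in slow-fast Hamiltonian systems, Phys. D 237 (2008), 2913--2921.

\bibitem{BH} W. Braun and K. Hepp, The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles, Comm. Math. Phys. 56 (1977), 101--113.

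\bibitem{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions, arXiv:2402.04695.

\bibitem{CC} J. A. Carrillo and Y.-P. Choi, Mean-field limits: from particle descriptions to macroscopic equations, Arch. Ration. Mech. Anal. 241 (2021), 1529--1573.

\bibitem{CDGS} J. A. Carrillo, T. D\k{e}biec, P. Gwiazda and A. \'Swierczewska-Gwiazda, Dissipative measure-valued solutions to the Euler--Poisson equation, arXiv:2109.07536.

\bibitem{CW} F. Cavalletti and M. Westdickenberg, The polar cone of the set of monotone maps, Proc. Amer. Math. Soc. 143 (2015), 781--787.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, Ann. of Math. 170 (2009), 1417--1436.

\bibitem{Dob} R. L. Dobrushin, Vlasov equations, Funct. Anal. Appl. 13 (1979), 115--123.

\bibitem{DJ} M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions: The 2D Vlasov--Poisson equation and fluctuations, arXiv:2608.04104.

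\bibitem{FP} M. Feistl-Held and P. Pickl, On the mean-field limit for the Vlasov--Poisson system, arXiv:2504.01471.

\bibitem{FPR} M. Fornasier, B. Piccoli and F. Rossi, Mean-field sparse optimal control, Philos. Trans. R. Soc. A 372 (2014), 20130400.

\bibitem{GT} V. Gelfreich and D. Turaev, Fermi acceleration in non-autonomous billiards, J. Phys. A 41 (2008), 212003.

\bibitem{HJ} M. Hauray and P.-E. Jabin, Particle approximation of Vlasov equations with singular forces: propagation of chaos, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015), 891--940.

\bibitem{Kn} A. Knauf, The $n$-centre problem of celestial mechanics for large energies, J. Eur. Math. Soc. 4 (2002), 1--114.

\bibitem{LP} D. Lazarovici and P. Pickl, A mean field limit for the Vlasov--Poisson system, Arch. Ration. Mech. Anal. 225 (2017), 1201--1231.

\bibitem{MNR} L. Mertz, V. Nersesyan and M. Rissel, Controllability and exponential mixing in singular interacting particle systems, arXiv:2607.08435.

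\bibitem{NN} P. T. Nam and T. T. Nguyen, Propagation of chaos with singular potentials: A weighted duality approach, arXiv:2611.25687.

\bibitem{Ser} S. Serfaty, Mean field limit for Coulomb-type flows, with an appendix by M. Duerinckx and S. Serfaty, Duke Math. J. 169 (2020), 2887--2935.

\bibitem{SW} L. Sz\'ekelyhidi Jr. and E. Wiedemann, Young measures generated by ideal incompressible fluid flows, Arch. Ration. Mech. Anal. 206 (2012), 333--366.

\bibitem{ZG} P. Zgliczy\'nski and M. Gidea, Covering relations for multidimensional dynamical systems, J. Differential Equations 202 (2004), 32--58.

\end{thebibliography}

\end{document}
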